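# On the minimal ramification problem for $\ell$-groups of odd order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell$ be an odd prime and $G$ a group of order $\ell^n$ and rank $d$. A Galois extension of $\mathbb Q$ with group $G$ has at least $d$ ramified primes, and it is conjectured that $d$ suffice. The known general upper bounds can be of the size of $n$. We prove that $G$ has a tame realization with at most $2d+O(\ell\log^4 2n)$ ramified primes, whatever its nilpotency class or derived length. For powerful groups and for groups of bounded exponent, $2d$ can be replaced by $d$. The same bounds hold for nilpotent groups of odd order.

## Introduction

Let $L/\mathbb Q$ be a tamely ramified Galois extension whose group $G$ is a finite $\ell$-group. The inertia groups are cyclic, and by Minkowski's theorem they generate $G$. Since $G$ is nilpotent, one inertia group for each ramified prime is already enough. Write $ram^t(G)$ for the least number of ramified primes in such an extension, and $d=\operatorname{rank}(G)$ for the least number of generators of $G$. Then $ram^t(G)\ge d$.

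The *minimal ramification problem* asks whether equality always holds. It is closely related to a conjecture of Boston and Markin [2] on arbitrary finite groups. Kisilevsky and Sonn [9] proved equality for a family of $\ell$-groups which Neftin [14] identified with the semiabelian ones; see also [8]. Equality is also known for odd $\ell$-groups of class two (Plans [19]) and for $3$-groups of order at most $3^5$ (Nomura [18]). For recent work over function fields, see Ellenberg and Shusterman [5].

Much less is known about an arbitrary group of order $\ell^n$. For odd $\ell$, the method of Scholz and Reichardt gives $ram^t(G)\le n$ (Serre [20]). Plans [19] sharpened this to
$$ram^t(G)\le d+\sum_{i=2}^{c-1}\operatorname{rank}\big(\gamma_i(G)/\gamma_{i+1}(G)\big),$$
where $\gamma_i(G)$ is the lower central series and $c$ is the class. Geyer and Jarden [6] and Markin and Ullom [12] obtained bounds of these two kinds over other base fields. These arguments spend a prime on each cyclic factor of a central series, and the resulting bounds can be close to $n$ even when $d$ is far smaller.

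In this paper we prove that for odd $\ell$ every group of order $\ell^n$ satisfies
$$d\ \le\ ram^t(G)\ \le\ 2d+16\,\ell\,(1+\log_2 n)^4 .$$
For fixed $\ell$, the conjectured value is therefore correct up to a factor $2$ and an additive power of $\log\log|G|$. The factor $2$ disappears for powerful groups and for groups of bounded exponent. We do not settle the exact problem, and the proof does not apply to $\ell=2$.

The proof has an arithmetic part and a group-theoretic part. The first shows that, given a normal subgroup $N$ with $r$ normal generators, one can pass from $G/N$ to $G/\gamma_{m+1}(N)$ with $r+O(m\log 2r)$ new primes, however many primes already ramify. We write Frobenius elements as words in inertia generators, following Fröhlich and Koch [10]. The coefficients of these words are Morishita's arithmetic Milnor invariants [13]. Terms which are linear in the most recent prime can be prescribed, by an argument in the style of Neukirch [16]. We cannot prescribe the other terms, but a Ramsey theorem makes them depend only on choices already made. The idea of selecting from a large supply of primes to deal with uncontrolled terms goes back to Shafarevich (see [17, §9.6]). It also appears in the grids of Smith [22] and Demeio [3].

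The second part shows that $\gamma_s(H)$, for $s>\log_2 n$ and any $H\le G$, lies in the normal closure of only $s^2$ elements of $H$. This lets us descend through $G$ in $O(s)$ steps, of which only two depend on $d$.

## $\ell$-groups as Galois groups with nearly minimal ramification

Fix an odd integer $e>1$ and an integer $c\ge1$. Let $\mathfrak V$ be the variety of nilpotent groups of class at most $c$ and exponent dividing $e$. For a finite set $S$, let $F(S)$ be the free group of $\mathfrak V$ on letters $x_p$, $p\in S$. It is finite. For $v\in F(S)$, $G\in\mathfrak V$ and $g\in G^S$, we write $v(g)$ for the value of $v$ at $g$. If $T\subseteq S$, *restriction* to $T$ is the retraction $F(S)\to F(T)$ which sends the other letters to $1$.

Call a prime *admissible* if it is $\equiv1 \pmod e$. For a finite set $S$ of admissible primes, let $\Gamma_S$ be the Galois group of the largest extension of $\mathbb Q$ which is unramified outside $S$ and has its group in $\mathfrak V$.

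A *marking* at an admissible prime $p$ consists of a decomposition group $D_p\subset G_{\mathbb Q}$, a lift $\tau_p\in D_p$ of a generator of tame inertia, and a lift $\sigma_p\in D_p$ of Frobenius. Since $p\equiv 1\pmod e$, homomorphisms from $D_p$ to a finite group in $\mathfrak V$ correspond to commuting pairs in that group, namely the images of $\tau_p$ and $\sigma_p$. Markings at the primes of $S$ give an epimorphism $F(S)\to\Gamma_S$, $x_p\mapsto\tau_p$.

A *frame* on $S$ is a family $y=(y_p)_{p\in S}$ in $F(S)$ such that, for some markings, this epimorphism takes each $y_p$ to the image of $\sigma_p$. A frame on $S$ restricts to a frame on any subset of $S$, and we say that it *extends* its restrictions.

**Proposition 1** (Fröhlich, Koch [10, Ch. 11]). *If $y$ is a frame on $S$, the kernel of $F(S)\to\Gamma_S$ is the normal closure of the commutators $[x_p,y_p]$.*

*Proof.* These commutators lie in the kernel. Both groups have abelianization $(\mathbb Z/e)^S$, so the kernel lies in the Frattini subgroup. If the kernel were larger than claimed, some quotient $E$ of $F(S)$ in which all $[x_p,y_p]$ vanish would be a central extension of $\Gamma_S$ by a group of prime order. The map $G_{\mathbb Q}\to\Gamma_S$ lifts to $E$ locally everywhere. By [20, §2.1] it lifts globally, and a twist by a Dirichlet character makes the lift unramified outside $S$. The lift is surjective, contradicting the definition of $\Gamma_S$. ∎

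Write $\Phi^j(G)$ for the iterated Frattini subgroups of $G$. An $\ell$-group $P$ of odd order is *powerful* if $[P,P]\le P^\ell$. We call a nilpotent group of odd order powerful if its Sylow subgroups are. Our main result is the following.

**Theorem 1.** *Let $G\neq 1$ be a finite nilpotent group of odd order and rank $d$. Let $\ell$ be the largest prime dividing $|G|$, let $n$ be the largest exponent in the prime factorization of $|G|$, and put $s=1+\lfloor\log_2n\rfloor$.*

*a) $ram^t(G)\le 2d+16\,\ell s^4$.*

*b) If no prime divides the exponent of $G$ more than $\varepsilon$ times, then $ram^t(G)\le d+6\,\ell\varepsilon s^2(s+\varepsilon)$.*

*c) If $G$ is powerful, then $ram^t(G)\le d+11s^3$.*

Combining this with the lower bound $d$ gives a consequence which we record before the proof.

**Corollary 1.** *Fix an odd prime $\ell$. Let $G$ run through $\ell$-groups of rank $d\to\infty$ with $\log\log|G|=o(d^{1/4})$. Then $d\le ram^t(G)\le(2+o(1))d$. If the groups are powerful or have bounded exponent, then $ram^t(G)=(1+o(1))d$.*

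The first two lemmas describe what can be achieved with one new prime.

**Lemma 1.** *Let $1\to A\to E\to\Gamma_S\to1$ be exact, with $E\in\mathfrak V$ finite and $A$ abelian. Suppose that $A$ is generated as a $\Gamma_S$-module by an element $x$, and that $u\in\Gamma_S$ fixes $x$. For each $p\in S$, let $\varphi_p:D_p\to E$ lift $D_p\to\Gamma_S$. Then there are an admissible prime $q\notin S$, a marking at $q$, and a lift $\varphi:G_{\mathbb Q}\to E$ unramified outside $S\cup\{q\}$, such that:*

1. *$\varphi|_{D_p}$ is conjugate to $\varphi_p$ by an element of $A$, for each $p\in S$;*
2. *$\varphi(\tau_q)=x$, and $\sigma_q$ has image $u$ in $\Gamma_S$.*

*Proof.* Let $L$ be the field with group $\Gamma_S$. Put $A'=\operatorname{Hom}(A,\mu_e)$ and $\Omega=G_{L(\mu_e)}$. As $L$ is unramified at the primes dividing $e$,
$$\operatorname{Gal}(L(\mu_e)/\mathbb Q)=\Gamma_S\times(\mathbb Z/e)^\times .$$
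The central element $(1,-1)$ acts as $-1$ on $A'$, which has odd order. Hence $H^1(\operatorname{Gal}(L(\mu_e)/\mathbb Q),A')=0$, and the restriction map
$$H^1(\mathbb Q,A')\longrightarrow\operatorname{Hom}(\Omega,A')\tag{1}$$
is injective. By Chebotarev's theorem, no nonzero class in $H^1(\mathbb Q,A')$ is locally trivial everywhere. By Poitou–Tate duality [17, §8.6], the same is true of $H^2(\mathbb Q,A)$. Local lifts exist at all places, so there is a global lift $\varphi_0$.

Let $\Sigma$ consist of $S$, the infinite place, the primes dividing $e$, and the primes ramified in $\varphi_0$. For $v\in\Sigma\setminus S$, choose an unramified local lift $\varphi_v$. For $v\in\Sigma$, let $c_v\in H^1(\mathbb Q_v,A)$ be the class which twists $\varphi_0$ into $\varphi_v$. Let $H\subset H^1(\mathbb Q,A')$ be the finite group of classes unramified outside $\Sigma$. Using the local Tate pairings, put
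$$\lambda(f)=\sum_{v\in\Sigma}\langle c_v,f\rangle_v\qquad(f\in H).$$
Fix an isomorphism $\log:\mu_e\to\frac1e\mathbb Z/\mathbb Z$.

The map $\Omega\to\operatorname{Hom}(H,\mu_e)$ given by $\omega\mapsto(f\mapsto f(\omega)(x))$ is onto. Indeed, suppose that $f(\omega)(x)=1$ for all $\omega$. By equivariance, each $f(\omega)$ kills all conjugates of $x$. These generate $A$, so $f=0$ by the injectivity of (1).

Take an element of $G_{\mathbb Q}$ above $(u,1)$. After multiplying it by a suitable element of $\Omega$, we obtain $\sigma$ above $(u,1)$ with
$$\log f(\sigma)(x)=-\lambda(f)\qquad(f\in H).$$
The left side does not depend on the cocycle representing $f$, since $\sigma$ fixes $x$ and $\mu_e$. By Chebotarev's theorem, choose $q\notin\Sigma$ with a Frobenius $\sigma_q$ which agrees with $\sigma$ on the extension of $L(\mu_e)$ cut out by $H$. Then $q$ is admissible.

By local duality, there is a character $\chi:D_q\to\mathbb Z/e$, surjective on inertia, such that $\langle\chi,b\rangle_q=\log b(\sigma_q)$ for all unramified $b\in H^1(\mathbb Q_q,\mu_e)$. Choose $\tau_q$ with $\chi(\tau_q)=1$. Since $D_q$ fixes $x$, we have a class $c_q=\chi\cdot x\in H^1(\mathbb Q_q,A)$. By construction,
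$$\sum_{v\in\Sigma\cup\{q\}}\langle c_v,f\rangle_v=0\qquad (f\in H).$$
The Poitou–Tate sequence now gives a class in $H^1(\mathbb Q,A)$ which is unramified outside $\Sigma\cup\{q\}$, equals $c_v$ at each $v\in\Sigma$, and agrees with $c_q$ on inertia at $q$. Twist $\varphi_0$ by this class. ∎

**Lemma 2.** *Let $y$ be a frame on $S$. Let $F'$ be the free group of $\mathfrak V$ on the $x_p$ and one more letter $x$, and let $X$ be the normal closure of $x$. Let $u\in F(S)$, and let $w_p\in X$ for $p\in S$. Then there are an admissible prime $q\notin S$ and a frame $y'$ on $S\cup\{q\}$ such that, with $x_q=x$,*
$$y'_p\equiv y_pw_p \pmod{[X,X]}\quad(p\in S),\qquad y'_q\equiv u\pmod X .$$
*In particular, $y'$ extends $y$.*

*Proof.* Let $K$ be the normal subgroup of $F'$ generated by $[X,X]$, $[x,u]$ and the $[x_p,y_pw_p]$. Put $E=F'/K$, and let $A$ be the image of $X$. By Proposition 1, $E/A=\Gamma_S$. Apply Lemma 1 with the local lifts $\tau_p\mapsto x_p$, $\sigma_p\mapsto y_pw_p$.

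The image of $\varphi$ contains a conjugate of each generator of the nilpotent group $E$, so $\varphi$ is onto. We may therefore conjugate the markings on $S$ by elements of $\varphi^{-1}(A)$ so that $\varphi(\tau_p)=x_p$ and $\varphi(\sigma_p)=y_pw_p$. With these markings, the projection $F'\to E$ factors through $\Gamma_{S\cup\{q\}}$. Let $K'\le K$ be the kernel of $F'\to\Gamma_{S\cup\{q\}}$.

Choose a frame $y'$ for these markings. Then $y'_p\equiv y_pw_p\pmod K$ for $p\in S$. The kernel of $\Gamma_{S\cup\{q\}}\to\Gamma_S$ is the image of $X$, so we can also arrange that $y'_q\equiv u\pmod X$.

Put $K_1=K'[X,X]\le K$. This group contains all $[x_p,y'_p]$ and $[x,y'_q]$. Hence every defining generator of $K$ lies in $K_1[K,F']$. Since $F'$ is nilpotent, $K=K_1$. We may therefore multiply each $y'_p$, $p\in S$, by an element of $K'$ to obtain the required congruence. The result is still a frame. ∎

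We next add several primes at once. Let $I=\{1,\dots,k\}$ be a set of new indices. In $F(S\sqcup I)$, let $X_i$ be the normal closure of $x_i$, and put $R=\prod_{i\in I}X_i$. For $T\subseteq I$, write $v_T$ for the restriction of $v$ to $S\sqcup T$. The following is a variant of a lemma of Higman [7].

**Lemma 3.** *Let $v\in F(S\sqcup I)$.*

*a) Suppose that $T\neq\emptyset$, that $v=v_T$, and that $v_{T'}=1$ for all proper subsets $T'\subset T$. Then $v\in\gamma_{|T|}(R)$. If also $v\in[X_i,X_i]$ for some $i\in T$, then $v\in\gamma_{|T|+1}(R)$.*

*b) If $j\ge 0$ and $v_T=1$ whenever $|T|\le j$, then $v\in\gamma_{j+1}(R)$.*

*Proof.* a) In the absolutely free group on $S\sqcup T$, let $\tilde R$ be the normal closure of the $x_h$, $h\in T$. It is free on the conjugates $x_h^a$, where $a$ runs through the free group on $S$. Consider the Magnus expansion $x_h^a\mapsto1+Z_{h,a}$.

Let $M_{h,b}$ consist of the elements of $\tilde R$ in whose expansion every nonconstant monomial has at least $b$ factors of the form $Z_{h,\ast}$. This is a subgroup, and it is stable under each endomorphism $\delta_{h'}$ which deletes a letter $x_{h'}$, $h'\in T$. The group $M_{h,1}$ is the kernel of $\delta_h$, and $[M_{h,1},M_{h,1}]\le M_{h,2}$.

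Lift $v$ to $\tilde v\in\tilde R$, taking $\tilde v\in M_{i,2}$ in the second case. Replace $\tilde v$ by $\tilde v\,\delta_h(\tilde v)^{-1}$, for each $h\in T$ in turn. The result still lifts $v$. It lies in every $M_{h,1}$, and in the second case also in $M_{i,2}$. Its nonconstant monomials thus have degree at least $|T|$, respectively $|T|+1$. Magnus's description of the lower central series of a free group gives the assertion.

b) Use descending induction on $j$, the case $j\ge k$ being trivial. By a), each $v_T$ with $|T|=j+1$ lies in $\gamma_{j+1}(R)$. The element $v\prod_{|T|=j+1}v_T^{-1}$ satisfies the hypothesis for $j+1$. ∎

For nonempty $T\subseteq I$, let $C_T$ be the subgroup generated by the left-normed commutators
$$[x_{i_1}^{a_1},\dots,x_{i_j}^{a_j}],$$
where $(i_1,\dots,i_j)$ is an ordering of $T$ and $a_1,\dots,a_j\in F(S)$. Put $C_\emptyset=1$. Deleting any letter of $T$ kills $C_T$.

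For nonempty $J\subseteq I$, a *label of type $J$* is a family $(w_{p,J})_{p\in S\sqcup J}$ with $w_{p,J}\in C_{J\setminus\{p\}}$. A *system* $w$ consists of one label of each type. There are finitely many systems. Products over subsets of $I$ will be taken in a fixed linear order which refines inclusion.

**Lemma 4.** *Let $y$ be a frame on $S$. To each system $w$ one can assign $k$ distinct admissible primes outside $S$, indexed by $I$, and a frame $y^w$ on $S\sqcup I$ extending $y$, with the following properties. Let $J\subseteq I$ be nonempty, let $i=\max J$, and let $p\in S\sqcup J$.*

1. *$(y_p^w)_J$ depends only on the labels of $w$ whose types are subsets of $J$.*
2. *If $p\ne i$, then $(y^w_p)_J\equiv(y_p^w)_{J\setminus\{i\}}\prod_Kw_{p,K}\pmod{[X_i,X_i]}$.*
3. *If $p=i$, then $(y_p^w)_{J\setminus\{i\}}=\prod_Kw_{p,K}$.*

*Both products run over the $K\subseteq J$ with $i\in K$ and $p\in S\sqcup K$.*

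*Proof.* Given disjoint finite sets $V_1,\dots,V_k$, a *face of type $J$* is a choice of one vertex from each $V_h$, $h\in J$. A *complex* is such a family of sets together with a label of type $J$ on each face of type $J$. We read the label of a face as a family of words in $S$ and the vertices of that face.

First we show that the vertices of any complex can be identified with primes, and $y$ extended to them, so that 2 and 3 hold on every face. Add the vertices one at a time by Lemma 2, beginning with $V_1$, then $V_2$, and so on. When adding a vertex $q$, make these choices.

- For $u$, take the product of the $q$-components of the labels of all faces with last vertex $q$, ordered by type.
- For $w_p$, take the product of the $p$-components of these labels, using only the faces which contain $p$ if $p\notin S$.

On restriction to $S$ and a given face with last vertex $q$, the factors coming from faces not contained in it become trivial. This gives 2 and 3. Later steps do not change these restrictions.

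To obtain 1, we use the theorem of Nešetřil–Rödl [15] and Abramson–Harrington [1]. It concerns finite linearly ordered sets with a fixed finite list of relations, each relation being a family of subsets of a given size. A copy of a structure is an induced substructure isomorphic to it, preserving the order. The theorem states that, given structures $\mathcal A,\mathcal B$ and a number of colours, there is a structure $\mathcal C$ such that every colouring of the copies of $\mathcal A$ in $\mathcal C$ is constant on the copies of $\mathcal A$ inside some copy of $\mathcal B$. By iteration, finitely many $\mathcal A$ can be treated at once.

Regard a complex as a structure, with $V_1<\dots<V_k$ and one relation for each pair consisting of a type and a label of that type. Let $\mathcal B$ be a complex containing, for each system $w$, a face of type $I$ whose subfaces carry the labels of $w$. For example, take these faces disjoint and give all remaining faces trivial labels. Choose $\mathcal C$ for $\mathcal B$ and all the structures $\mathcal A$ induced on faces of $\mathcal B$, with $|F(S\sqcup I)|^{|S|+k}$ colours.

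Make $\mathcal C$ into a complex as follows. Keep the elements which satisfy exactly one unary relation, and let the type of that relation determine the part $V_h$. If a face of type $J$ satisfies exactly one relation of type $J$, give it the corresponding label. Otherwise give it the trivial label. This preserves the labels on every copy of $\mathcal B$ and of each $\mathcal A$.

Realize this complex by primes as above. Colour each face of type $J$ by the restriction of the frame to $S$ and that face, viewed as a family in $F(S\sqcup J)$. In a suitable copy of $\mathcal B$, the colour of a face depends only on its type and the labels of its subfaces. Let $y^w$ be the frame on the face of this copy which corresponds to $w$. ∎

Let $G\in\mathfrak V$ be finite and $N\trianglelefteq G$. A *solution modulo $N$* consists of a frame $y$ on a set $S$ and a tuple $g\in G^S$ such that the $g_p$ generate $G$ modulo $N$ and all $y_p(g)$ lie in $N$. Its *size* is $|S|$. The empty set gives a solution modulo $G$. By Proposition 1, a solution modulo $1$ makes $G$ a quotient of $\Gamma_S$. Since admissible primes do not divide $|G|$, it shows that $ram^t(G)\le|S|$.

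**Proposition 2.** *Let $N$ be the normal closure in $G$ of $r$ elements, and let $m\ge1$. Every solution modulo $N$ extends to a solution modulo $\gamma_{m+1}(N)$ with*
$$k=r+m\big(4+\lfloor\log_3(1+r/m)\rfloor\big)$$
*additional primes.*

*Proof.* We first choose $z_1,\dots,z_k\in N$ such that any $k-m$ of them have normal closure $N$. This is the Gilbert–Varshamov argument. It suffices to generate $N/[N,G]\Phi(N)$, and we may treat each Sylow subgroup separately. So consider $k$ random vectors in an $\mathbb F_\ell$-space of dimension at most $r$, where $\ell\ge3$. Write $k=r+mh$, and note that $r/m+h<3^{h-2}$. The probability that some $k-m$ of the vectors lie in a hyperplane is at most
$$\ell^r\binom km\ell^{m-k}\le\left(\frac{3(r/m+h)}{3^{h-1}}\right)^m<1 .$$

Let $(y,g)$ be the given solution, and put $g'=(g,z_1,\dots,z_k)$. This tuple generates $G$. We seek a system $w$ such that $y^w_p(g')\in\gamma_{m+1}(N)$ for all $p\in S\sqcup I$.

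Let $t\ge1$. Put $j=t$ if $p\in S$, and $j=t-1$ if $p\in I$. Suppose that $j\ge1$, and that two systems $w,w'$ have the same labels for all types of size less than $t$. We claim that
$$y_p^{w'}\equiv y_p^w\prod_{|J|=t,\ p\in S\sqcup J}w_{p,J}^{-1}w'_{p,J}\pmod{\gamma_{j+1}(R)}.\tag{2}$$

Put $v=(y_p^w)^{-1}y_p^{w'}$. Both frames extend $y$, so property 1 of Lemma 4 gives $v_T=1$ if $|T|<j$, and also if $|T|=j$ and $p\in T$. By Lemma 3 b),
$$v\equiv\prod_{|T|=j,\ p\notin T}v_T\pmod{\gamma_{j+1}(R)} .$$
For such a $T$, let $J=T$ if $p\in S$, and $J=T\cup\{p\}$ if $p\in I$. Put $i=\max J$ and $c_T=w_{p,J}^{-1}w'_{p,J}\in C_T$. If $p=i$, property 3 gives $v_T=c_T$. Otherwise $i\in T$, and properties 1 and 2 give $v_Tc_T^{-1}\in[X_i,X_i]$. This element has trivial restriction to each proper subset of $T$, so it lies in $\gamma_{j+1}(R)$ by Lemma 3 a). This proves (2).

Next, let $1\le j\le m$. We show that the groups $C_T(g')$ with $|T|=j$ and $p\notin T$ generate $\gamma_j(N)$ modulo $\gamma_{j+1}(N)$. Since the entries of $g$ generate $G$ modulo $N$, the group $N/\gamma_2(N)$ is generated by the elements $z_i^{a(g)}$, $a\in F(S)$. This remains true when any $m$ indices $i$ are excluded. Now expand a $j$-fold commutator multilinearly, one entry at a time. At each entry, exclude $p$ and the indices already used. At most $j$ indices are ever excluded, so the assertion follows.

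We can now choose the labels in order of size. For every system $w$, all $y^w_p(g')$ lie in $N$. For $p\in S$ this holds because $y^w$ extends $y$. For $p\in I$ it follows from property 3 with $J=\{p\}$.

At step $t=1,\dots,m+1$, change only the labels whose types have size $t$. Consider a $p$ for which $1\le j\le m$. By induction, $y_p^w(g')\in\gamma_j(N)$. By (2) and the generation statement, we can choose the components $w'_{p,J}$ so that $y_p^{w'}(g')\in\gamma_{j+1}(N)$. The choices for different $p$ are independent. In the last step, (2) shows that the values for $p\in S$ remain in $\gamma_{m+1}(N)$. After that step all the values lie in $\gamma_{m+1}(N)$. ∎

It remains to find suitable normal subgroups. In the next three lemmas, $G,\ell,n,s$ are as in Theorem 1, so that $n<2^s$. Each statement can be checked on Sylow subgroups, and in the proofs we assume that $G$ is an $\ell$-group. The first lemma is a noncommutative relative of the theorem of Eakin and Sathaye [4] on reductions of ideals.

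**Lemma 5.** *Every subgroup $H\le G$ has $s^2$ elements whose normal closure in $H$ contains $\gamma_s(H)$.*

*Proof.* Let $f:V^a\times M\to W$ be a multilinear map of finite-dimensional $\mathbb F_\ell$-spaces whose values span $W$, and suppose that $\dim W<2^a$. Let $U_1,\dots,U_a$ be independent, uniformly random $s$-tuples of vectors in $V$. Let $W_i$ be the span of the values $f(v_1,\dots,v_a,\mu)$ with $v_i\in U_i$. We claim that
$$\operatorname{Prob}\,(W_1+\dots+W_a\ne W)\le a\,\ell^{-s}.\tag{3}$$

For $a=0$ we have $W=0$. For $a>0$, put $W'=W_1+\dots+W_{a-1}$. Fix $U_a$. One of $W_a$ and $W/W_a$ has dimension less than $2^{a-1}$. Apply the induction hypothesis to that space, with $\langle U_a\rangle\otimes M$ or $V\otimes M$, respectively, in place of $M$. It follows that, except with probability at most $(a-1)\ell^{-s}$, either $W_a\subseteq W'$ or $W'+W_a=W$.

Now fix $U_1,\dots,U_{a-1}$ with $W'\ne W$. The vectors $v$ with $f(V,\dots,V,v,M)\subseteq W'$ form a proper subspace of $V$. Hence the event $W_a\subseteq W'\neq W$ has probability at most $\ell^{-s}$. This proves (3).

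Apply (3) to the $s$-fold commutator map, with
$$V=H/\Phi(H),\qquad M=\mathbb F_\ell,\qquad W=\gamma_s(H)/\gamma_{s+1}(H)\gamma_s(H)^\ell .$$
Since $s\ell^{-s}<1$, some choice of the $U_i$ gives $W_1+\dots+W_s=W$. Lift these $s^2$ vectors to $H$, and let $\bar H$ be the quotient by their normal closure. Then $\gamma_s(\bar H)=\gamma_{s+1}(\bar H)\gamma_s(\bar H)^\ell$, which forces $\gamma_s(\bar H)=1$. ∎

**Lemma 6.** *Let $H\le G$, and suppose that no prime divides the exponent of $H$ more than $\varepsilon\ge1$ times. Put $m=\ell\varepsilon s^2$. Then $\gamma_{m+1}(H)\le\gamma_s(\Phi(H))$.*

*Proof.* Passing to a quotient, we may assume that $\gamma_s(\Phi(H))=1$. Refine the lower central series of $\Phi(H)$ by taking $\ell$-th powers in each factor. This gives an $H$-invariant series with at most $(s-1)\varepsilon$ factors. Each factor $M$ is a module of dimension at most $n$ over
$$\mathbb F_\ell[H/\Phi(H)]=\mathbb F_\ell[t_1,t_2,\dots]/(t_1^\ell,t_2^\ell,\dots).$$

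Let $0\ne\mu\in M$. Let $t^a$ be the largest monomial, in the graded lexicographic order, with $t^a\mu\ne0$. The vectors $t^b\mu$, for $t^b$ dividing $t^a$, are linearly independent. To see this, multiply a supposed relation by $t^{a-b}$, where $t^b$ is its smallest monomial; only the term $t^a\mu$ survives.

Since $n<2^s$, fewer than $s$ variables occur in $t^a$, and so $\deg t^a<\ell s$. Thus the $\ell s$-th power of the augmentation ideal kills $M$. The class of $H$ is therefore at most $1+(s-1)\varepsilon\ell s\le m$. ∎

**Lemma 7.** *a) $\Phi^s(G)$ is powerful.*

*b) Let $P\le G$ be powerful, and put $P_j=\Phi^{2^j-1}(P)$. Then $P_0=P$, $P_s=1$, and $\gamma_{2s}(P_j)\le\gamma_s(P_{j+1})$.*

*Proof.* a) The argument follows Lubotzky and Mann [11]. Put $P=\Phi^s(G)$, and let $\Delta$ be the augmentation ideal of $\mathbb F_\ell[G]$. By induction, $\Phi^j(G)\subseteq1+\Delta^{2^j}$. Hence $P$ acts trivially on every $\mathbb F_\ell[G]$-module of dimension at most $n$.

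Suppose that $\bar P=P/P^\ell$ is not abelian. Choose a $G$-invariant subgroup $M\le\bar P$ which contains $Z(\bar P)$ with index $\ell$. Then $M$ is elementary abelian, so $P$ centralizes it. This contradicts $M\ne Z(\bar P)$.

b) A subgroup $M$ is *powerfully embedded* in $P$ if $[M,P]\le M^\ell$. By [11], if $M$ and $M'$ are powerfully embedded, then so are $M^\ell$ and $[M,M']$, and $\Phi^w(M)=M^{\ell^w}$. By a lemma of Shalev [21], also
$$[M^{\ell^a},M'^{\,\ell^b}]=[M,M']^{\ell^{a+b}}.$$
It follows that $\gamma_a(P^{\ell^w})=\gamma_a(P)^{\ell^{aw}}$ and $\gamma_{a+1}(P)\le\gamma_a(P)^\ell$. Therefore
$$\gamma_{2s}(P^{\ell^w})=\gamma_{2s}(P)^{\ell^{2sw}}\le\gamma_s(P)^{\ell^{s(2w+1)}}=\gamma_s(P^{\ell^{2w+1}}).$$
Take $w=2^j-1$. Finally, $P_s=1$ because $2^s-1\ge n$. ∎

The proofs use only upper bounds for $n$ and $\ell$, so these lemmas also hold in quotients of $G$, with the same $s$ and $\ell$.

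**Proof of Theorem 1.** Let $e$ and $c$ be the exponent and class of $G$. Every subgroup of a quotient of $G$ is generated by $n$ elements. Thus an application of Proposition 2 costs at most $r+m(4+s)$ primes, and at most $5m$ primes if $r\le m$. We use it in two ways.

(i) *Let $\bar G$ be a quotient of $G$ with $\Phi^t(\bar G)=1$, where $t\ge1$. Suppose that no prime divides its exponent more than $\varepsilon$ times. Then $\bar G$ has a solution modulo $1$ of size at most $d+\ell\varepsilon s^2(s+5t)$.*

Put $H_j=\Phi^j(\bar G)$ and $m=\ell\varepsilon s^2$. By Lemma 6, $\gamma_{m+1}(H_j)\le\gamma_s(H_{j+1})$. Apply Proposition 2 to the empty solution with $N=\bar G$. This gives a solution modulo $\gamma_s(H_1)$ of size at most $d+m(4+s)$.

Suppose that we have a solution modulo $\gamma_s(H_j)$, where $1\le j<t$. By Lemma 5, there are $s^2$ elements whose normal closure $N$ in $\bar G$ satisfies $\gamma_s(H_j)\le N\le H_j$. Our solution is also a solution modulo $N$. With at most $5m$ more primes, it extends to a solution modulo $\gamma_{m+1}(N)\le\gamma_s(H_{j+1})$. After $t-1$ such steps we reach $\gamma_s(H_t)=1$. This proves (i).

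(ii) *Let $P\trianglelefteq G$ be powerful, and let $N\le P$ be the normal closure in $G$ of $r$ elements. Then a solution modulo $N$ extends to a solution modulo $1$ with at most $r+11s^3$ more primes.*

Take $m=2s$, and let $P_j$ be as in Lemma 7. A first application of Proposition 2 costs at most $r+10s^2$ primes and gives a solution modulo $\gamma_s(P_1)$. As in (i), Lemmas 5 and 7 b) let us pass from $\gamma_s(P_j)$ to $\gamma_s(P_{j+1})$ with at most $s^2+10s^2$ primes. Since $P_s=1$, this proves (ii).

a) Put $P=\Phi^s(G)$, which is powerful by Lemma 7 a). Apply (i) to $G/P$ with $t=\varepsilon=s$. We obtain a solution $(y,\bar g)$ of size $k\le d+6\ell s^4$. Lift $\bar g$ to a tuple $g$ in $G$. It generates $G$, because $P\le\Phi(G)$.

The $k$ elements $y_p(g)$ lie in $P$, and $(y,g)$ is a solution modulo their normal closure. By (ii),
$$ram^t(G)\le 2k+11s^3\le2d+16\,\ell s^4 .$$

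b) The group $P=\Phi^s(G)$ is powerful, so the hypothesis on the exponent gives $\Phi^\varepsilon(P)=1$. Apply (i) to $G$ with $t=s+\varepsilon$.

c) Apply (ii) to the empty solution, with $N=P=G$. ∎

*Example 1.* Let $\ell$ be odd and $r\ge3$. Let $\mathcal O$ be the quotient of $\mathbb F_\ell[t_1,\dots,t_r]$ by all monomials which have degree greater than $r$ or involve at least three variables. Let $G$ be the kernel of $SL_2(\mathcal O)\to SL_2(\mathbb F_\ell)$. Since $\mathfrak{sl}_2(\mathbb F_\ell)$ is perfect, the lower central series of $G$ is its congruence filtration. Thus $d=3r$, the class is $r$, and $n=3r^2+3\binom r2^2$. The bounds of Serre and Plans are both asymptotic to $3r^4/4$. Theorem 1 gives
$$3r\le ram^t(G)\le6r+O(\ell\log^4r).$$

*Remark 1.* Let $G$ be an $\ell$-group, and let $B$ be a bound from Theorem 1 which applies to it. Then $G\times(\mathbb Z/\ell)^k$ satisfies the exact equality $ram^t=\operatorname{rank}$ for every $k\ge B-d$. Indeed, $G$ is a quotient of some $\Gamma_S$, and we may enlarge $S$ to have $d+k$ elements. Complete a basis of $\operatorname{Hom}(G,\mathbb Z/\ell)$ to a basis of $\operatorname{Hom}(\Gamma_S,\mathbb Z/\ell)$. The resulting map $\Gamma_S\to G\times(\mathbb Z/\ell)^k$ is onto, by Burnside's basis theorem. For a powerful group, $11s^3$ additional cyclic factors suffice.

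*Remark 2.* The arithmetic use of odd order is the injectivity of (1). For $2$-groups this map can have a kernel, and the words in Lemma 2 can no longer be chosen independently. Quadratic reciprocity is the first instance of this constraint.
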